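# Low-entropy level set flows do not disconnect, in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$, and let $\Sigma\subset\mathbb R^{n+1}$ be a closed connected hypersurface with entropy at most that of $\mathbb S^{n-1}\times\mathbb R$. We prove that its level set flow stays connected and determine the homotopy type of the complement at every time. We deduce the low-entropy Schoenflies theorem in the remaining dimensions $n\ge6$. More generally, we restrict the topological changes of the flow below each cylindrical entropy threshold, and obtain the sharp entropy bound for closed hypersurfaces with nontrivial homology in a given degree.

## 1. Introduction

Hypersurfaces are smooth and embedded. The entropy [CM1] of $\Sigma^n\subset\mathbb R^{n+1}$ is
$$\lambda(\Sigma)=\sup_{y,\ \tau>0}\ (4\pi\tau)^{-n/2}\int_\Sigma e^{-|x-y|^2/4\tau}\,d\mathcal H^n .$$
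Put $\Lambda_j=\lambda(\mathbb S^j)=\lambda(\mathbb S^j\times\mathbb R^l)$. Then $\pi/2>\Lambda_1>\Lambda_2>\cdots$. Let $\Gamma_t$ be the level set flow of a closed hypersurface $\Sigma$, and let $T$ be its extinction time. For $U\subset\mathbb R^{n+1}\times[0,\infty)$, write $U[t]$ for its slice at time $t$ and $U[a,b]=U\cap\{a\le t\le b\}$. Let $W=\{(x,t):x\notin\Gamma_t\}$.

### Previous results

Suppose that $\Sigma$ is connected and $\lambda(\Sigma)\le\Lambda_{n-1}$.

* For $n=2$, Bernstein and L. Wang [BW1] showed that the flow is smooth until it disappears.
* For $n=3$, Bernstein and S. Wang [BeWa] proved that $\Gamma_t$ is connected and that $W[t]$ has at most two components. This is the theorem we improve.
* For $n=3$, Bernstein and L. Wang [BW3] proved that $\Sigma$ is isotopic to the round sphere; see also [CCMS]. For $n\ge4$ they showed that $\Sigma$ is a homology sphere, conditionally on hypotheses about minimal cones and shrinkers [BW2].
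* The strongest results known to me are those of Chodosh, Mantoulidis and Schulze [CMS]. For $n\le5$, a small perturbation of $\Sigma$ flows smoothly to a round point. In those dimensions they also prove that generic flows with $\lambda\le\Lambda_1$ have only spherical and cylindrical singularities, and classify hypersurfaces with $\lambda\le\Lambda_{n-2}$. For $n\ge6$ their results are conditional, in particular on a spectral hypothesis for low-entropy shrinkers.

In all dimensions, Hershkovits and White [HW] proved that a closed *self-shrinker* with $H_i\ne0$ has entropy at least $\Lambda_i$. That bound is false for general hypersurfaces when $0<i<n/2$ (see §7).

### New results

Throughout, $n\ge2$ is arbitrary.

**Theorem A.** *Let $\Sigma\subset\mathbb R^{n+1}$ be a closed connected hypersurface with $\lambda(\Sigma)\le\Lambda_{n-1}$.*

1. *For every $t\in[0,T]$, the set $\Gamma_t$ is connected and $W[t]$ has at most two components.*
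2. *For every $t\in[0,T]$, the unbounded component of $W[t]$ is homotopy equivalent to $\mathbb S^n$. The bounded component, if there is one, is contractible.*
3. *$\Sigma$ is a homotopy sphere. If $n\ge5$, it bounds a smooth ball and is smoothly isotopic to the round sphere.*

*None of these statements holds with a larger constant in place of $\Lambda_{n-1}$.*

Together with [CMS], part (3) gives the isotopy statement in every dimension. Theorem A comes from the case $k=n-1$ of the analysis behind the next two theorems.

**Theorem B.** *Let $1\le k\le n-1$, and let $\Sigma\subset\mathbb R^{n+1}$ be a closed hypersurface with $\lambda(\Sigma)\le\Lambda_k$. For all $0\le a<b$:*

1. *the pair $(W[a,b],W[a])$ is $(k+1)$-connected;*
2. *$H_i(W[a,b],W[b];G)=0$ for all $i\ge n-k$ and every abelian group $G$.*

*Consequently, over any field, the Čech Betti numbers $\dim\check H^q(\Gamma_t)$ are finite and nonincreasing in $t$ for $n-k-1\le q\le k+1$.*

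**Theorem C.** *Let $\Sigma\subset\mathbb R^{n+1}$ be closed and connected. If $\lambda(\Sigma)\le\Lambda_k$, where $1\le k\le n-1$, then there is a map from $\Sigma$ to a finite complex of dimension at most $n-k-1$ that is injective on $\pi_i$ and $H_i(\,\cdot\,;G)$ for all $i\le k$. In particular, for $1\le i\le n-1$,*
$$H_i(\Sigma;G)\neq0\quad\Longrightarrow\quad\lambda(\Sigma)>\Lambda_{\max(i,\,n-i)} .$$
*This constant is optimal for every $n$ and $i$.*

There is no genericity, mean convexity or non-fattening assumption, and no hypothesis on shrinkers or cones. For $n\le5$ these theorems overlap substantially with [CMS] and its consequences. The main advance is that they hold for all $n\ge6$. We do not claim that the flow itself provides the isotopy in Theorem A(3).

### Method

We do not classify the singularities of $\Gamma_t$. Instead we study the spatial critical points of the smooth Evans–Spruck approximations $u^\varepsilon$ of the level set function. At a critical point where $|u^\varepsilon_t|$ is not small, the graph blows up to an eternal flow whose curvature is dominated by a positive Jacobi field. Our main analytic result, Theorem 3.1, says that such a flow is convex. This bounds the Morse index. The other critical points are made topologically harmless by tilting the level slightly in time.

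The spacetime formulation follows White [W1, W5], who treated the mean convex case in [W5]. For Morse theory of flows with cylindrical singularities, see [BSW]. Comparing curvature with a positive Jacobi field goes back to [EH, Hu, CM1]. The fact that such fields outgrow the curvature at noncylindrical singularities underlies [CMS]. It is used in [CM2] to prove that $u_t\to0$ at such singularities in $\mathbb R^3$, at the first singular time.

**Conventions.** Set $N=n+1\ge3$. In §§2–4, flows are $N$-dimensional in $\mathbb R^{N+1}$. The shape operator $A$ is signed so that the velocity is $H\nu$, where $H=\operatorname{tr}A$. Time derivatives are taken along normal trajectories, and $\nabla_t$ is the tangential part of the ambient time derivative. Write $\square=\partial_t-\Delta$. Then
$$(\nabla_t-\Delta)A=|A|^2A .$$
A *Jacobi field* is a solution of $\square\varphi=|A|^2\varphi$. Examples are $H$ and $\langle\nu,e\rangle$ for a constant vector $e$.

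## 2. Brakke flows of low entropy

Fix $\Lambda<\Lambda_1$. Let $\mathfrak F$ be the class of unit-regular, cyclic mod 2, integral Brakke flows in $\mathbb R^{N+1}$ that are defined for all $t\in\mathbb R$ and have entropy at most $\Lambda$. It contains all smooth properly embedded eternal flows with this entropy bound. A point of the spacetime support is *regular* if the flow is smooth with multiplicity one in a spacetime neighborhood of it. We use the following standard facts [Hu, I, W3, W4].

* The class $\mathfrak F$ is sequentially compact and invariant under translations and parabolic dilations. Supports converge locally in the Hausdorff sense. Convergence is smooth near regular points of the limit.
* Tangent flows and blow-downs (tangent flows at $-\infty$) have the form $\sqrt{-t}\,S$ for $t<0$. Here $S$ is an integral varifold, stationary for Gaussian area. When a flow in $\mathfrak F$ has this form with $S\neq0$, we call $S$ a *shrinker of $\mathfrak F$*.
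* A point with a multiplicity-one planar tangent flow is regular. A flow in $\mathfrak F$ with a multiplicity-one planar blow-down is a static hyperplane.

**Lemma 2.1.**

(a) *A shrinker of $\mathfrak F$ that is invariant under translation by an $(N-1)$-dimensional subspace is a multiplicity-one hyperplane.*

(b) *For a flow in $\mathfrak F$, every time slice of the singular set is $\mathcal H^{N-1}$-null.*

(c) *The regular part of a shrinker of $\mathfrak F$ is connected, real analytic, and dense in its support.*

*Proof.* First consider a shrinker of the form $C\times\mathbb R^{N-m}$, where $C$ is a stationary $m$-dimensional cone and $1\le m\le3$. We show by induction on $m$ that it is a multiplicity-one hyperplane.

If $m=1$, then $C$ has fewer than four rays counted with multiplicity, since $\Lambda<2$. The number is even by cyclicity. So $C$ is a line.

If $m=2$ or $3$, the inductive hypothesis applied to tangent cones shows that the link is smooth and embedded with multiplicity one. For $m=2$ it is a great circle. For $m=3$ it is a closed minimal surface in $\mathbb S^3$ of area at most $4\pi\Lambda<2\pi^2$. Such a surface has genus zero by Marques–Neves [MN, Theorem B], and is therefore an equator by Almgren [Al].

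(a) By the case $m=1$, the shrinker is smooth. It is thus the product of $\mathbb R^{N-1}$ with a properly embedded shrinking curve. Such a curve is a line or a circle [AL], and $\Lambda<\Lambda_1$ excludes the circle.

(b) By the above, a shrinker at a singular point has at most $N-2$ independent translation symmetries, and at most $N-4$ if it is a cone. White's stratification theorem [W2] bounds the parabolic Hausdorff dimension of the singular set by the maximal number of such symmetries, with two added in the case of static cones. So this dimension is at most $N-2$.

(c) Density follows from (b), and analyticity from elliptic regularity. By (b) and the area ratio bounds, the usual cutoff argument shows that each component of the regular part is itself stationary for Gaussian area. Each therefore has Gaussian area at least $1$, by monotonicity for the self-similar flow it generates. Since $\Lambda<2$, there is only one component. ∎

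For a regular point $Y$, let $P(Y)$ be its *regular past*. This is the set of earlier points that can be joined to $Y$ by a path in the regular set along which time strictly increases. It is connected and open in the regular set.

Suppose that a region of the regular set is parametrized as the product of a connected open set and an open time interval, and that it meets $P(Y)$ at time $t$. Then all its points with time at most $t$ lie in $P(Y)$. This gives two properties.

**(P1)** Each time slice of $P(Y)$ is a union of components of that slice of the regular set.

**(P2)** If $X\in\overline{P(Y)}$ is regular, then all strictly earlier points of any such product neighborhood of $X$ lie in $P(Y)$.

**Lemma 2.2.** *Let $Y$ be a regular point of $\mathcal M\in\mathfrak F$. Suppose that a fixed $(N-1)$-dimensional subspace $V$ is tangent to the time slices at every point of $P(Y)$. Then $\mathcal M$ is a static hyperplane.*

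*Proof.* Write $P=P(Y)$ and $Z=\overline P$.

*The set $Z$ is $V$-invariant.* Fix $t$ and $0\ne e\in V$. Locally $P[t]$ is the product of an $(N-1)$-manifold and an interval in direction $e$. The projection along $e$ of the singular set at time $t$ is $\mathcal H^{N-1}$-null. Hence, for a dense set of $x\in P[t]$, the line $x+\mathbb Re$ contains no singular point. Its intersection with $P[t]$ is open in the line, because $e$ is tangent to $P[t]$. It is closed by (P1). So the line lies in $P[t]$, and the claim follows by taking closures.

*The set $Z$ reaches the blow-down.* Translate so that $(0,0)\in P$. Let $x'$ be the projection of $x$ to the two-plane $V^\perp$, and put $h=|x'|^2+3t$. Wherever $V$ is tangent, $\square h=1$.

Given $t_1<0$, the function $h$ attains a nonpositive minimum on $Z\cap\{t_1\le t\le0\}$, along an entire translate of $V$. By Lemma 2.1(b), that translate contains a regular point. If its time exceeded $t_1$, then (P2) would give $\square h\le0$ there, a contradiction. Thus $Z[t_1]$ contains a plane $x+V$ with $|x|^2\le3|t_1|$.

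It follows that the shrinker $S$ of any blow-down contains a translate of $V$ in its support. This translate contains a regular point $y$. Convergence to the blow-down is smooth near $(y,-1)$, so (P2) shows that $V$ is tangent to an open piece of $S$. By Lemma 2.1(c), it is tangent to the whole regular part. The argument of the first step shows that $S$ is $V$-invariant. By Lemma 2.1(a), $S$ is a multiplicity-one hyperplane, so $\mathcal M$ is a static hyperplane. ∎

## 3. A convexity theorem

**Theorem 3.1.** *Let $M_t\subset\mathbb R^{N+1}$, $t\in\mathbb R$, be a smooth, connected, properly embedded, nonflat mean curvature flow with bounded curvature and entropy at most $\Lambda<\Lambda_1$. Suppose that $|A|\le K\varphi$ for a constant $K$ and a positive Jacobi field $\varphi$. Then:*

1. *For one choice of unit normal, $A\ge0$ everywhere.*
2. *Every blow-down is a multiplicity-one round cylinder $\mathbb S^j\times\mathbb R^{N-j}$, where $2\le j\le N$ and $\Lambda_j\le\Lambda$.*
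3. *If $\langle\nu,e\rangle>0$ everywhere for some constant vector $e$, then $\operatorname{rank}A\ge j+1$ everywhere.*

We use two ingredients of Hamilton's maximum principle [Ha]. Let $B$ be a symmetric endomorphism field with $(\nabla_t-\Delta)B=|A|^2B$.

**(H1)** Extend a unit tangent vector $v$ at a point $X$ by parallel transport along radial geodesics and then in time. The function $\psi=\langle Bv,v\rangle$ satisfies $\square\psi=|A|^2\psi$ and $|\nabla\psi|\le|\nabla B|$ at $X$. Consequently, if $B\ge0$, the sum of its $m$ smallest eigenvalues is a viscosity supersolution of the heat equation.

**(H2)** If $B\ge0$ has constant rank on an open spacetime set, then $\ker B$ is parallel along time slices there. Indeed, for a section $v$ of the kernel, differentiating $Bv=0$ gives
$$0=\langle(\nabla_tB)v,v\rangle=\langle(\Delta B)v,v\rangle=2\sum_i\langle B\nabla_iv,\nabla_iv\rangle .$$

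Let $\kappa$ be the largest eigenvalue of $A$. Fix any choice of normal for which $\kappa>0$ somewhere. Multiplying $\varphi$ by a constant and changing $K$, we may assume
$$\sup\kappa/\varphi=1 .$$
Define the regularity scale at $X=(x,t)$ by
$$r(X)=\sup\{\rho:\ |A|\le\rho^{-1}\text{ on the flow in }B_\rho(x)\times(t-\rho^2,t+\rho^2)\}\in(0,\infty).$$

**Lemma 3.2.** *Suppose that $(\kappa/\varphi)(X_i)\to1$. Translate $X_i$ to the origin and dilate by $r(X_i)^{-1}$. A subsequence converges to a flow in $\mathfrak F$ that is regular at the origin. Near the origin, for $t\le0$, its slices are pieces of round cylinders $\mathbb S^j\times\mathbb R^{N-j}$ with $j\ge2$, and $A\ge0$ for the limiting normal.*

*Proof.* The rescaled flows have $|A|\le1$ in the unit parabolic ball. So near the origin a subsequential limit $\mathcal M$ is a finite union of smooth sheets. Only one sheet, counted with multiplicity, passes through the origin, since $\Lambda<2$. Thus the origin is regular. Also, $\mathcal M$ is not a static hyperplane, since otherwise smooth convergence would contradict $r(0)=1$. Let $P=P(0)$, and pass to a subsequence along which the normals converge.

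The rescaled Jacobi fields $\varphi_i=r(X_i)\varphi$ satisfy
$$|A_i|\le K\varphi_i,\qquad \varphi_i-\kappa_i\ge0,\qquad \varphi_i(0)\le2,\qquad(\varphi_i-\kappa_i)(0)\to0 .$$
Apply the parabolic Harnack inequality along the paths defining $P$. It shows that the $\varphi_i$ are locally uniformly bounded over $P$. A subsequence therefore converges smoothly on $P$ to a Jacobi field $\varphi_\infty\ge0$.

By (H1), $\varphi_i-\kappa_i$ is a nonnegative supersolution of the heat equation. If its limit were positive somewhere in $P$, the weak Harnack inequality along a path to the origin would bound $(\varphi_i-\kappa_i)(0)$ away from zero. Hence
$$\varphi_\infty=\kappa\quad\text{and}\quad|A|\le K\varphi_\infty\qquad\text{on }P .$$

If $\varphi_\infty(Y)=0$ for some $Y\in P$, the strong maximum principle gives $\varphi_\infty=0$ on $P(Y)$. Then $A=0$ and $\nu$ is constant on $P(Y)$. By Lemma 2.2, $\mathcal M$ would be a static hyperplane. So $\kappa$ is a smooth positive Jacobi field on $P$.

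The tensor $B=\kappa I-A\ge0$ satisfies $(\nabla_t-\Delta)B=|A|^2B$ and has nontrivial kernel $E$. On the dense open set where its rank is locally constant, $E$ is parallel by (H2). Sectional curvatures between $E$ and $E^\perp$ therefore vanish. By the Gauss equation and $\kappa>0$, we get $A=0$ on $E^\perp$. By continuity,
$$A=\kappa\Pi\qquad\text{on }P,$$
where $\Pi$ is a spatially parallel orthogonal projection of constant rank $j\ge1$. The evolution equations for $A$ and $\kappa$ give $\nabla_t\Pi=0$. The Codazzi equation reads
$$d\kappa(v)\,\Pi w=d\kappa(w)\,\Pi v .$$
Thus $d\kappa$ vanishes on $\ker A$, and it vanishes identically if $j\ge2$.

For a section $w$ of $\ker A$, the normal components of its ambient space and time derivatives are $\langle A\,\cdot,w\rangle$ and $dH(w)$. Both vanish. The tangential components lie in $\ker A$. Hence $\ker A$ is a fixed subspace of $\mathbb R^{N+1}$ on $P$, and Lemma 2.2 excludes $j=1$.

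So $j\ge2$ and $\nabla A=0$, and the slices of $P$ are locally round cylinders. Finally, $\partial_t\kappa=j\kappa^3>0$, so this description extends to $t=0$ near the origin with $\kappa>0$. ∎

Set $\sigma=1/(8N)$. On the cylinders of Lemma 3.2 we have $H>|A|>0$ and $\nabla A=0$. Arguing by contradiction, we obtain constants $\gamma_0,c>0$ such that
$$\varphi\le(1+\gamma_0)\kappa\quad\Longrightarrow\quad\kappa\le|A|\le H,\qquad|\nabla A|\le\sigma\kappa^2,\qquad r\kappa\ge c.\tag{3.1}$$

The next lemma shows that these almost extremal points are visible in every blow-down.

**Lemma 3.3.** *Let $0<\gamma\le\gamma_0$, and let $X_0=(x_0,t_0)$ satisfy $\varphi<(1+\gamma/4)\kappa$. Put $C_1=2N(N+1)$. For every $R>0$ there is a point $(x,t)$ of the flow with*
$$t\le t_0,\qquad|x-x_0|^2+t_0-t\le63R^2,\qquad\varphi\le(1+\gamma)\kappa,\qquad H\le C_1/R .$$

*Proof.* Put $d=(|x-x_0|^2+t_0-t+R^2)^{1/2}$, and consider the compact subset
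$$D=\{t\le t_0,\ \ d\le8R,\ \ \varphi\le(1+\gamma)\kappa\}$$
of the flow. Suppose that the conclusion fails. Then $Hd>C_1$ on $D$, and in particular $d-1/H\ge d/2$. On $D$ define
$$F=\frac\varphi\kappa+\frac{\gamma}{4R}\Big(d-\frac1H\Big).$$
We have $F(X_0)<1+\gamma/2$. On the other hand, $F\ge1+\gamma$ wherever $d=8R$ or $\varphi=(1+\gamma)\kappa$. So $F$ attains its minimum at a point $X$ that has a backward neighborhood in the flow contained in $D$.

Apply (H1) to $A$ and a top eigenvector at $X$. This gives a smooth function $\psi\le\kappa$ with equality at $X$. Replacing $\kappa$ by $\psi$ in $F$ produces a smooth function $\tilde F$ that also has a backward local minimum at $X$. Let
$$\mathcal L=\square-2\langle\nabla\log\psi,\nabla\,\cdot\,\rangle .$$
At $X$ we have $\mathcal L\tilde F\le0$, and the quotient rule gives $\mathcal L(\varphi/\psi)=0$. Hence $\mathcal L(d-1/H)\le0$ at $X$.

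By (3.1), $|\nabla\log\psi|\le\sigma H$ and $|\nabla H|\le\sqrt N\sigma H^2$ at $X$. Since $\square d^2=-(2N+1)$ and $|\nabla d|\le1$,
$$\mathcal Ld\ge-\frac{N+1}{d}-2\sigma H .$$
Moreover,
$$\mathcal L\Big(-\frac1H\Big)=\frac{|A|^2}{H}+\frac{2|\nabla H|^2}{H^3}-\frac{2\langle\nabla\log\psi,\nabla H\rangle}{H^2}\ge\frac HN-2\sqrt N\sigma^2H .$$
Adding these gives
$$\mathcal L\Big(d-\frac1H\Big)\ge\frac H{2N}-\frac{N+1}d>0,$$
a contradiction. ∎

*Proof of Theorem 3.1.* Place the spacetime origin at a point where $A\ne0$. Let $R_i\to\infty$ be scales defining a blow-down, with shrinker $S$.

Apply Lemma 3.3 with $R=R_i$ and with $\gamma=\gamma_i\to0$ sufficiently slowly. Using (3.1), we obtain points $X_i=(x_i,t_i)$ such that
$$(\kappa/\varphi)(X_i)\to1,\qquad|x_i|^2+|t_i|\le64R_i^2,\qquad\limsup t_i/R_i^2\le0,\qquad r(X_i)\ge cR_i/C_1 .$$
Also $r(X_i)\le9R_i$ for large $i$, because $A\neq0$ at the origin. Thus, along a subsequence, the limit in Lemma 3.2 is a translate and dilate of the blow-down, based at a point with $t\le0$.

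So the regular part of $S$ contains an open piece of a round cylinder $\mathcal C$ with $j\ge2$. By Lemma 2.1(c), it is contained in $\mathcal C$. It is open and closed in $\mathcal C\setminus\operatorname{sing}S$, which is connected by Lemma 2.1(b). Hence $S=\mathcal C$ with multiplicity one. This proves (2).

Convergence to the blow-down is therefore smooth for $t<0$. By Lemma 3.2, along our subsequence $\nu$ converges to the *inward* normal of the shrinking cylinder. If $A$ had a negative eigenvalue somewhere, the whole argument would apply to $-\nu$, starting from this subsequence. Then $-\nu$ would also converge to the inward normal along a further subsequence, which is impossible. This proves (1).

For (3), suppose that $\operatorname{rank}A\le j$ at some point. By (H1) and the strong maximum principle, $\operatorname{rank}A\le j$ at all earlier times. For a suitable very negative $t$, the hypersurface $M_t/\sqrt{-t}$ contains a $C^2$-small graph $\mathcal U$ over $\mathbb S^j(\sqrt{2j})\times B_1^{N-j}$. On $\mathcal U$, and at nearby times, the rank is exactly $j$.

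By (H2), $\ker A$ is parallel on $\mathcal U$. As in Lemma 3.2, it is then a fixed subspace $V$ of dimension $N-j$. So $\nu$ maps $\mathcal U$ into the unit $j$-sphere of $V^\perp$. Its restriction to the graph over $\mathbb S^j(\sqrt{2j})\times\{0\}$ is an immersion of a closed $j$-manifold, and hence is onto that sphere. Thus $\nu$ takes two opposite values, contradicting $\langle\nu,e\rangle>0$. ∎

## 4. Critical points of the regularized flow

Let $u_0\in C^\infty(\mathbb R^N)$ equal a constant $c_\infty$ outside a compact set. Let $u$ be the viscosity solution of the level set equation with initial value $u_0$. Evans and Spruck [ES, §4] showed that the problems
$$u^\varepsilon_t=\Big(\delta_{ij}-\frac{u^\varepsilon_iu^\varepsilon_j}{\varepsilon^2+|Du^\varepsilon|^2}\Big)u^\varepsilon_{ij},\qquad u^\varepsilon(\cdot,0)=u_0,\tag{4.1}$$
have smooth bounded solutions converging locally uniformly to $u$. For each unit vector $\xi$, the function $Ce^{t-\xi\cdot x}$ is a supersolution for the linear operator in (4.1). Therefore
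$$|u^\varepsilon-c_\infty|\le Ce^{t-|x|},\tag{4.2}$$
with $C$ independent of $\varepsilon$. In particular, the convergence is uniform on each $\mathbb R^N\times[0,b]$.

The graphs $M^\varepsilon_t\subset\mathbb R^{N+1}$ of $u^\varepsilon/\varepsilon$ move by mean curvature. They carry the Jacobi field
$$\omega=\langle\nu,e_{N+1}\rangle=\frac{\varepsilon}{\sqrt{\varepsilon^2+|Du^\varepsilon|^2}} .$$
By Ecker and Huisken [EH, §4], these entire graphs have bounded gradient and curvature, and $\sup_{M_t^\varepsilon}|A|/\omega$ is bounded by its initial value. Hence
$$|A|\le K\omega/\varepsilon,\qquad K=\sup|D^2u_0| .\tag{4.3}$$

Fix $1\le k\le n-1$. Call $s$ a *good value* if it is a regular value of $u_0$ and $\lambda(\{u_0=s\})<\Lambda_k$. The value $c_\infty$ is not good. Entropy is continuous under smooth deformations of closed hypersurfaces, so the good values form an open set.

**Proposition 4.1.** *Let $J$ be a compact set of good values, and let $b,\eta>0$. The following holds for all sufficiently small $\varepsilon$. At any point of $\mathbb R^N\times[0,b]$ where*
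$$u^\varepsilon\in J,\qquad Du^\varepsilon=0,\qquad|\Delta u^\varepsilon|\ge\eta,$$
*the matrix $D^2u^\varepsilon$ has at least $k+2$ nonzero eigenvalues with the sign of $\Delta u^\varepsilon$.*

*Proof.* Suppose that the conclusion fails at points $(x_i,t_i)$, with $\varepsilon_i\to0$. Choose $\delta>0$ so that the closed $2\delta$-neighborhood $J'$ of $J$ consists of good values. Then $|Du_0|$ is bounded below on $u_0^{-1}(J')$, and
$$\Lambda:=\max_{s\in J'}\lambda(\{u_0=s\})<\Lambda_k .$$

Translate the point of $M^{\varepsilon_i}_{t_i}$ over $x_i$ to the spacetime origin and dilate by $1/\varepsilon_i$. The new flows, with coordinates $(y,\tau)$, start at time $-\tau_i=-t_i/\varepsilon_i^2$. By (4.3) they satisfy $|A|\le K\omega\le K$. At the origin,
$$\omega=1,\qquad A=D^2u^{\varepsilon_i}(x_i,t_i).$$

*Step 1: $\tau_i\to\infty$.* Fix $\rho>0$. Points of the rescaled initial hypersurface with $|y|\le\rho$ correspond to values of $u_0$ within $\rho\varepsilon_i^2$ of $J$. So, for large $i$, we have $\omega\le C\varepsilon_i+|y|^2/\rho^2$ on the whole initial hypersurface. Since $\square\omega\le K^2\omega$ and $\square(|y|^2+2N\tau)=0$, the maximum principle gives, at the origin,
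$$e^{-K^2\tau_i}\le C\varepsilon_i+2N\tau_i/\rho^2 .$$
As $\rho$ is arbitrary, $\tau_i$ has no bounded subsequence.

*Step 2: the entropy bound.* Let $(\bar x,\bar z)\in\mathbb R^N\times\mathbb R$ satisfy $\operatorname{dist}(\varepsilon\bar z,J)\le\delta$, and let $0<\bar t\le b+1$. We claim that
$$\int_{M_0^\varepsilon}(4\pi\bar t)^{-N/2}e^{-(|x-\bar x|^2+|z-\bar z|^2)/4\bar t}\,d\mathcal H^N\le(1+C\varepsilon^2)\Lambda+\frac C\varepsilon\,e^{-\delta^2/(4\varepsilon^2(b+1))}.\tag{4.4}$$

On the part where $\varepsilon z\in J'$, the slice at height $z$ is $\{u_0=\varepsilon z\}$, and $|\nabla z|^{-1}\le1+C\varepsilon^2$. The Gaussian factors into an $n$-dimensional Gaussian in $x$ and a one-dimensional Gaussian in $z$. The coarea formula then gives the first term. On the remaining part, $|z-\bar z|\ge\delta/\varepsilon$ and the area element is at most $C\varepsilon^{-1}dx$. This gives the second term.

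By (4.4) and Huisken's monotonicity formula, every Gaussian integral of the rescaled flows with fixed time, center and scale has upper limit at most $\Lambda$.

*Step 3: the limit.* By the curvature and area bounds, a subsequence converges smoothly to a properly immersed eternal flow with entropy at most $\Lambda<2$. This flow is therefore embedded with multiplicity one. Keep the component through the origin. It satisfies $\omega\ge0$ and $|A|\le K\omega$. It is nonflat, since $|H|\ge\eta$ at the origin.

If $\omega$ vanished somewhere, it would vanish at all earlier times. The flow would then be a hyperplane at those times, and hence always. So $\omega>0$, and Theorem 3.1 applies.

Since $\Lambda_j\le\Lambda<\Lambda_k$, we have $j\ge k+1$. Thus $D^2u^{\varepsilon_i}(x_i,t_i)$ converges to a semidefinite matrix of rank at least $k+2$. For large $i$ this contradicts the choice of $(x_i,t_i)$. ∎

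## 5. Morse theory in spacetime

We recall what Morse theory on manifolds with boundary [Br, La] gives for the time function.

Let $Q\subset\mathbb R^N\times[a,b]$ be defined by one or two smooth inequalities $w\ge0$, whose zero sets are compact, disjoint and contained in $Q$. Call a point *critical* if $w=0$ and $D_xw=0$ there. Assume that at every critical point
$$a<t<b,\qquad w_t\ne0,\qquad\det D_x^2w\ne0 .\tag{5.1}$$
Let $p$ be the number of positive eigenvalues of $D_x^2w$ at such a point. Then, up to homotopy equivalence relative to the indicated slice:

* $Q$ is obtained from $Q[a]$ by attaching one $p$-cell for each critical point with $w_t>0$;
* $Q$ is obtained from $Q[b]$ by attaching one $p$-cell for each critical point with $w_t<0$.

To check the signs, note that $t$ has no interior critical points. Near a critical point with $w_t>0$ we have $Q=\{t\ge g(x)\}$, and $D^2g=-D_x^2w/w_t$ has index $p$ there. Near one with $w_t<0$, the field $-\partial_t$ points into $Q$, so the homotopy type of the sublevel sets of $t$ does not change. The second statement follows by reversing time.

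**Proposition 5.1.** *Let $I=(\alpha,\beta)\neq\mathbb R$ be an open interval, each of whose finite endpoints is a limit of good values in $I$. Let $U=u^{-1}(I)$ and $0\le a<b$. Every compact set $C\subset U[a,b]$ is contained in sets $Q,Q'\subset U[a,b]$ such that, up to relative homotopy equivalence:*

1. *$Q$ is obtained from $Q[a]$ by attaching finitely many cells of dimension at least $k+2$;*
2. *$Q'$ is obtained from $Q'[b]$ by attaching finitely many cells of dimension at most $n-k-1$.*

*In particular, $(U[a,b],U[a])$ is $(k+1)$-connected, and $H_i(U[a,b],U[b];G)=0$ for $i\ge n-k$.*

*Proof.* We may assume $C\neq\emptyset$. We treat two finite endpoints; for an infinite endpoint, omit the corresponding inequality.

Choose good values $\alpha',\beta'\in I$ with $u(C)\subset(\alpha',\beta')$. Choose $\delta>0$ so that
$$J=[\alpha'-2\delta,\alpha'+2\delta]\cup[\beta'-2\delta,\beta'+2\delta]$$
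consists of good values and lies in $I\setminus u(C)$. Put $\eta=\delta/b$. Fix $\varepsilon$ so small that Proposition 4.1 applies and $|u^\varepsilon-u|<\delta/2$ on $\mathbb R^N\times[0,b]$.

For $\theta=\pm\eta$, define on $\mathbb R^N\times[a,b]$
$$w_1=u^\varepsilon-\alpha'-\theta t,\qquad w_2=\beta'-u^\varepsilon-\theta t,\qquad Q_\theta=\{w_1\ge0,\ w_2\ge0\}.$$
Then $C\subset Q_\theta\subset U[a,b]$ and $w_1+w_2>0$. On the two zero sets we have $u^\varepsilon\in J$, so they are compact by (4.2).

At a critical point of $w\in\{w_1,w_2\}$, equation (4.1) gives $w_t=\Delta w-\theta$. Proposition 4.1 therefore implies the following at such a point.

* If $\theta=\eta$ and $w_t\ge0$, then $D_x^2w$ has at least $k+2$ positive eigenvalues.
* If $\theta=-\eta$ and $w_t\le0$, then $D_x^2w$ has at least $k+2$ negative eigenvalues. It thus has at most $N-k-2=n-k-1$ positive ones.

By compactness, these implications persist under $C^2$-small perturbations of $w$ supported in a fixed compact set. So do the inclusions above.

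Add to each $w$ a function $\chi(x)(c_0+\xi\cdot x)$, where $\chi$ is a cutoff equal to $1$ on a sufficiently large ball. By Sard's theorem, for almost every small $(c_0,\xi)$, zero is a regular value of the map $(w,D_xw)$ and is not attained at $t=a$ or $t=b$. At a zero of this map its Jacobian determinant is $\pm w_t\det D_x^2w$, so (5.1) holds. Take $Q$ and $Q'$ to be the perturbed sets $Q_\eta$ and $Q_{-\eta}$.

The last assertion follows because relative homotopy and homology classes have compactly supported representatives. ∎

## 6. Proofs of the theorems

### Choice of the level set function

Suppose that $\lambda(\Sigma)\le\Lambda_k$. We want a function $u_0$ as in §4 with the following property.

$(*)$ *We have $c_\infty<0$ and $\Sigma=\{u_0=0\}$, zero is a regular value, and all sufficiently small $s\ne0$ are good.*

If $\lambda(\Sigma)<\Lambda_k$, a smoothly truncated signed distance function works.

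Suppose next that $\lambda(\Sigma)=\Lambda_k$ and that $\Sigma$ is a self-shrinker up to translation and dilation. It is connected because $\Lambda_k<2$, and it is not round because $\Lambda_k>\Lambda_n$. Let $f>0$ be the first eigenfunction of its stability operator. The normal graphs of $sf$ have entropy strictly less than $\lambda(\Sigma)$ for all small $s\neq0$; see [CM1, Theorem 0.15] and the proof of [CIMW, Lemma 1.2]. These graphs foliate a neighborhood of $\Sigma$, and we take them as the level sets of $u_0$.

In the remaining case, the smooth flow satisfies $\lambda(\Gamma_t)<\Lambda_k$ for all small $t>0$. Indeed, the entropy of a closed hypersurface is attained, and equality in the monotonicity formula would make $\Sigma$ a shrinker. (This reduction is also used in [BeWa].) The flow is an ambient isotopy for a short time, so each assertion for $\Sigma$ follows from the same assertion for $\Gamma_t$ with $t$ small.

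We may therefore assume $(*)$. Put $U^\pm=\{\pm u>0\}$, so that $W=U^+\sqcup U^-$.

### Proof of Theorem B

Proposition 5.1, with $I=(0,\infty)$ and $I=(-\infty,0)$, gives (1) and (2).

The map $H_i(W[a])\to H_i(W[a,b])$ is therefore onto for $i\le k+1$. The map $H_i(W[b])\to H_i(W[a,b])$ is injective for $i\ge n-k-1$. So the Betti numbers of $W[t]$ are nonincreasing in degrees $n-k-1\le i\le k+1$. They are finite at $t=0$. This range of degrees is invariant under $i\mapsto n-i$, and Alexander duality gives $\check H^q(\Gamma_t)\cong\tilde H_{n-q}(W[t])$. ∎

### Proof of Theorem C

Replacing $\Sigma$ by a nearby level set, we may assume $\lambda(\Sigma)<\Lambda_k$. Let $U=\{|u|<\delta\}$ with $\delta$ small. Then $U[0]$ is a tubular neighborhood of $\Sigma$. Comparison with shrinking spheres gives $u(\cdot,b)\equiv c_\infty$ for large $b$, so $U[b]=\emptyset$.

By Proposition 5.1, the inclusion $\Sigma\times\{0\}\to U[0,b]$ induces isomorphisms on $\pi_i$ and $H_i$ for $i\le k$. It factors through a set $Q'$ with $Q'[b]=\emptyset$. This set has the homotopy type of a finite complex of dimension at most $n-k-1$, which proves the first assertion.

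In particular, $H_i(\Sigma;G)=0$ for $n-k\le i\le k$. Taking $k=\max(i,n-i)$ gives the entropy bound. Optimality is proved in §7. ∎

### Proof of Theorem A

Now $k=n-1$. The sets $U^\pm[0]$ are connected, and the pairs $(U^\pm[0,t],U^\pm[0])$ are $n$-connected. Hence $U^\pm[0,t]$ is path connected.

Only $0$-cells occur in Proposition 5.1(2). So each component of $Q'$ either deformation retracts onto its part of the final slice, or misses that slice and is contractible. This has two consequences.

* If $U^\pm[t]\ne\emptyset$, then $U^\pm[t]\to U^\pm[0,t]$ is a weak homotopy equivalence.
* If $U^\pm[t]=\emptyset$, then $U^\pm[0,t]$ is weakly contractible.

In particular, each $U^\pm[t]$ is connected or empty, so $W[t]$ has at most two components. The unbounded one is $U^-[t]$.

For $b>T$ we have $U^+[b]=\emptyset$ and $U^-[b]=\mathbb R^{n+1}$. So both sets $U^\pm[0,b]$ are weakly contractible, and therefore both sets $U^\pm[0]$ are $(n-1)$-connected. It follows that every nonempty $U^\pm[t]$ is $(n-1)$-connected, and that $H_n(U^\pm[t])$ is a quotient of $H_n(U^\pm[0])$.

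Alexander duality with integer coefficients gives
$$H_n(U^+[t])\oplus H_n(U^-[t])\cong\check H^0(\Gamma_t),$$
and the right side is the group of locally constant integer functions on $\Gamma_t$. At $t=0$ this group is $\mathbb Z$, and a large sphere represents a nonzero class in $H_n(U^-[0])$. Thus $H_n(U^+[0])=0$ and $H_n(U^-[0])=\mathbb Z$.

Consequently $H_n(U^+[t])=0$ and $\check H^0(\Gamma_t)$ is cyclic for every $t$. For $t\le T$ the set $\Gamma_t$ is nonempty, so it is connected and $H_n(U^-[t])=\mathbb Z$. This proves (1).

Open subsets of $\mathbb R^{n+1}$ have no homology above degree $n$. The Hurewicz and Whitehead theorems now give (2).

By Theorem C, $\Sigma$ is $(n-1)$-connected, so it is a homotopy sphere. By (2), it bounds a compact contractible domain. A compact contractible smooth manifold of dimension at least six with simply connected boundary is diffeomorphic to a ball, by Smale's theorem [Mi, §9]. Any two equally oriented embeddings of the closed $(n+1)$-ball in $\mathbb R^{n+1}$ are ambient isotopic [P]. This proves (3). ∎

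## 7. Sharpness

Let $1\le m\le n-1$, and let $f>0$ be a smooth function on the unit sphere $\mathbb S^m\subset\mathbb R^{n+1}$. For small $\rho$, let $\Sigma_\rho\cong\mathbb S^m\times\mathbb S^{n-m}$ be the tube of radius $\rho f$ about $\mathbb S^m$.

Its area in any ball of radius $R$ is at most $C\min(R^n,\rho^{n-m}R^m)$. So its Gaussian integrals at length scales at least $L\rho$ are $O(L^{m-n})$. At length scales at most $L\rho$, they subconverge as $\rho\to0$ to Gaussian integrals of a round $\mathbb S^{n-m}\times\mathbb R^m$, a hyperplane, or the empty set. Hence
$$\limsup_{\rho\to0}\lambda(\Sigma_\rho)\le\Lambda_{n-m}.$$
Taking $m=\min(i,n-i)$ proves optimality in Theorem C. Taking $m=1$ proves it for Theorem A(2) and (3).

For Theorem A(1), take $m=1$ and four equally spaced points $p_1,\dots,p_4$ on the circle. Choose $f=1$ near $p_1,p_3$ and $f=3n$ near $p_2,p_4$. By comparison with spheres, $\Gamma_t\cup U^+[t]$ lies in a $C\rho$-neighborhood of the circle for $t\le2\rho^2$. Comparison with the balls $B_{2n\rho}(p_2)$ and $B_{2n\rho}(p_4)$ shows that $p_2,p_4\in U^+[2\rho^2]$. So $\Gamma_{2\rho^2}$ has points near both.

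At $p_1$, use centered coordinates $(y,z)\in\mathbb R^n\times\mathbb R$, with the $z$-axis tangent to the circle. Consider the standard hyperboloid barrier
$$q=|y|^2-z^2/4+t .$$
The trace of $D^2q$ on any $n$-plane is at least $2(n-1)-\frac12>q_t$. So $q$ obeys the maximum principle on the level set flow. Apply this to the part of the flow near $p_1$ with $|z|\le L\rho$ and $t\le2\rho^2$. For $L$ large and then $\rho$ small, we have $q<0$ on the flow where $|z|=L\rho$, and $q<\frac32\rho^2$ initially. Hence $q\le\frac32\rho^2$ throughout.

Thus $\Gamma_{2\rho^2}$ misses the cross-section $z=0$ at $p_1$. The same holds at $p_3$. So $\Gamma_{2\rho^2}$ is disconnected, although $\limsup_{\rho\to0}\lambda(\Sigma_\rho)\le\Lambda_{n-1}$. ∎
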